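# Sharp heat kernel estimates for the conformal extension operator on every step-two Carnot group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garofalo and Tralli computed the heat kernel, with pole at the origin, of the conformal extension operator on groups of Heisenberg type. We compute it on every step-two Carnot group and for every pole, and we determine its size up to multiplicative constants, uniformly in space and time. On groups of Heisenberg type the estimate is in closed form. The method also gives sharp estimates, optimal Gaussian bounds, and the form of the small-time behaviour for the heat kernel of every step-two group, abnormal points included.

## 1. Introduction

Let $\mathbb G=\mathbb R^m\times\mathbb R^k$ be a step-two Carnot group. It is given by an injective linear map $\lambda\mapsto J_\lambda$ from $\mathbb R^k$ to the skew-symmetric $m\times m$ matrices, with $\langle J_\lambda z,z'\rangle=\lambda\cdot[z,z']$. Put $U_\lambda=iJ_\lambda$, which is Hermitian, and $j(u)=u/\sinh u$. On $\mathbb C^m$ we use the real inner product of $\mathbb R^{2m}$.

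The sub-Laplacian $\mathcal L=\sum X_i^2$ has the Gaveau–Hulanicki–Cygan heat kernel (see [GT, §4])
$$p_t(z,\sigma)=\frac{2^k}{(4\pi t)^{m/2+k}}\int_{\mathbb R^k}e^{-i\sigma\cdot\lambda/t}\det j(U_\lambda)^{1/2}\,e^{-\langle U_\lambda\coth U_\lambda\,z,z\rangle/4t}\,d\lambda.\tag{1}$$
For $s<1$ put $\alpha=1-s$. We study the extension operator of [FGMT, GT],
$$\mathfrak L_s=\mathcal L+\partial_y^2+\frac{1-2s}{y}\partial_y+\frac{y^2}4\Delta_\sigma\quad\text{on }\mathbb G\times[0,\infty),$$
with reflection at $y=0$ and reference measure $d\mu=\frac{2\pi^\alpha}{\Gamma(\alpha)}y^{1-2s}\,dy\,dg$.

Let $d_{\mathbb G}$ be the Carnot–Carathéodory distance from the identity of $\mathbb G$. Let $d$ be the control distance of the fields $X_i,\partial_y,\frac y2\partial_{\sigma_l}$ on $\mathbb G\times\mathbb R$. Unless stated otherwise, the constants in $\lesssim$ and $\asymp$ depend only on $\mathbb G$ and $s$.

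### Previous results

*Formulas.* Garofalo and Tralli [GT, Theorem 4.1] found the heat kernel of $\mathfrak L_s$ when $\mathbb G$ is of Heisenberg type, $0<s<1$, and the pole is the origin. Garofalo [Ga] treated arbitrary poles for the operator without the term $\mathcal L$. Both formulas are oscillatory integrals.

*Sharp estimates.* Matching upper and lower bounds for $p_t$ are known on special groups:

- groups of Heisenberg type (Eldredge [El], Li [Li1]);
- nonisotropic Heisenberg groups and generalized Heisenberg-type groups (Li–Zhang; see [LZ1] and the account in [LMZ]);
- the free group on three generators (Li–Mao–Zhang [LMZ]).

Chen, Li, Tang and Yang [CLTY] recently obtained such bounds for the Grushin operator.

*Arbitrary step-two groups.* The best global bounds I know of are those of Varopoulos and Sikora (see [LMZ, §1]):
$$c_\varepsilon e^{-d_{\mathbb G}^2/(4-\varepsilon)}\le p_1\le C(1+d_{\mathbb G})^{m+2k-1}e^{-d_{\mathbb G}^2/4}.\tag{2}$$
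At a fixed point with no abnormal minimizer, Barilari, Boscain and Neel [BBN] proved small-time bounds corresponding to the prefactors $d_{\mathbb G}^{-k}$ and $d_{\mathbb G}^{m-1}$.

Li [Li2] introduced operator convexity into the subject. Li and Zhang [LZ2] rewrote (1) as an integral with positive integrand and determined $d_{\mathbb G}$. The use below of convexity and of finitely many auxiliary Gaussian variables follows their ideas.

### Results

Set $\mathcal I_\alpha(u)=\sum_{n\ge0}\frac{(u/2)^{2n}}{n!(\alpha)_n}=\Gamma(\alpha)(u/2)^{1-\alpha}I_{\alpha-1}(u)$.

**Theorem 1 (formula).** For every step-two group and every $s<1$, the heat kernel $q_t((g,y),(g',\eta))$ of $\mathfrak L_s$ with respect to $\mu$ is
$$\frac{2^k}{(4\pi t)^{\frac m2+k+\alpha}}\int_{\mathbb R^k} e^{-\frac{i\sigma\cdot\lambda}t}\det j(U_\lambda)^{\frac12}j(|\lambda|)^\alpha\, e^{-\frac{\langle U_\lambda\coth U_\lambda z,z\rangle+(y^2+\eta^2)|\lambda|\coth|\lambda|}{4t}}\,\mathcal I_\alpha\Big(\frac{y\eta\, j(|\lambda|)}{2t}\Big)d\lambda,$$
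where $(z,\sigma)=g'^{-1}g$.

This contains [GT, Theorem 4.1] and is the easy part of the paper. The main results are the estimates. By scaling it suffices to state them at $t=1$.

Put $N=m+1$, $\epsilon=1/(N+1)$, $r_0=\pi(N+\frac12)$, and
$$K=\{\theta\in\mathbb R^k:\|J_\theta\|\le r_0\},$$
a compact convex set. Let $\epsilon_n=\epsilon$ for $n\le N$ and $\epsilon_n=1$ for $n>N$. For $x=(x_1,\dots,x_N)\in\mathbb C^{mN}$, set $x_n=z$ when $n>N$. For $\tau\ge0$ and $\theta\in K$ define
$$\Lambda(x,\theta)=\frac12\sum_{n\ge1}\langle U_\theta(\pi n-\epsilon_nU_\theta)^{-1}x_n,x_n\rangle,$$
$$\phi_\tau(x,\theta)=\frac{|z|^2}4+\sum_{n\le N}\frac{|x_n-z|^2}{2(1-\epsilon)}+\sigma\cdot\theta-\tau|\theta|^2-\Lambda(x,\theta).$$
The series converges because $\langle U_\theta z,z\rangle=0$. The function $\phi_\tau$ is concave in $\theta$, by (6) below. Let $\theta(x)$ be its maximizer on $K$ of least norm, and put
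$$D_\tau(x)=\phi_\tau(x,\theta(x)),\qquad H_\tau(x)=-\nabla_\theta^2\phi_\tau(x,\theta(x)).$$
Finally, let $\tau_0=(y^2+y\eta+\eta^2)/12$ and
$$E(\tau)=\sup_{0\le\vartheta<\pi}\Big\{\vartheta^2\tau+\frac{\vartheta\,[(y^2+\eta^2)\cos\vartheta-2y\eta]}{4\sin\vartheta}\Big\},$$
$$W(\tau)=\big(y+(1+\tau)^{-1/2}\big)\big(\eta+(1+\tau)^{-1/2}\big).$$

**Theorem 2 (sharp estimates).** On every step-two group, for every $s<1$, and uniformly in $z,\sigma,y,\eta$,
$$q_1\asymp\int_{\tau_0}^\infty\!\!\int_{\mathbb C^{mN}}\frac{W(\tau)^{s-1/2}\,e^{-D_\tau(x)-E(\tau)}}{\sqrt{(1+\tau)\det(I+H_\tau(x))}}\,dx\,d\tau,\qquad p_1\asymp\int_{\mathbb C^{mN}}\frac{e^{-D_0(x)}\,dx}{\sqrt{\det(I+H_0(x))}}.$$
Moreover $\min_{x,\,\tau\ge\tau_0}(D_\tau+E)=d^2/4$ and $\min D_0=d_{\mathbb G}^2/4$.

These integrals are finite-dimensional and involve no cancellation. They are not closed forms, and the example in Theorem 5 shows that an algebraic prefactor is impossible in general. The next three results are explicit. Put
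$$\rho^2=1+|z|^2+|\sigma|+y^2+\eta^2.$$

**Theorem 3 (closed form).** If $\mathbb G$ is of Heisenberg type, then for all $s<1$ and all pairs of points,
$$q_1\asymp\rho^{-k}\,\delta^{-m/2}(y\eta+\delta)^{s-1/2}e^{-d^2/4},\qquad \delta=\frac{1+\rho\sqrt{|z|^2+y^2+\eta^2}}{\rho^2}.$$

**Theorem 4 (optimal Gaussian bounds).** On every step-two group,
$$(1+d_{\mathbb G})^{-k}e^{-d_{\mathbb G}^2/4}\lesssim p_1\lesssim(1+d_{\mathbb G})^{m-2}e^{-d_{\mathbb G}^2/4}.\tag{3}$$
The exponent $-k$ is optimal on every such group. The exponent $m-2$ is attained on all Heisenberg groups. Also
$$q_1\gtrsim\rho^{-k}W_*^{s-1/2}e^{-d^2/4},$$
where $W_*=1+y\eta$ if $s\le\frac12$, and $W_*=(y+\rho^{-1})(\eta+\rho^{-1})$ if $s>\frac12$.

Thus (3) improves both sides of (2) on every step-two group.

**Theorem 5 (small time).** For every point $g$ of every step-two group there are $a\in\mathbb Q$ and an integer $b\ge0$ such that
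$$p_t(g)\asymp t^{-a}|\log t|^b\,e^{-d_{\mathbb G}(g)^2/4t},\qquad 0<t\le\tfrac12,$$
with constants depending on $g$. The same holds for $q_t$, with $d$ in place of $d_{\mathbb G}$, whenever $y\eta>0$ or $s\in\mathbb Q$. The value $b=1$ occurs on a group with $m=6$, $k=3$.

The main new tool is Lemma 6. It allows the saddle point to be confined to the fixed compact set $K$ at the cost of only a constant factor.

## 2. Proof of Theorem 1

For $\beta\ge\alpha$, $R\ge0$, $0\le2r\le R^2$ and $u=\vartheta^2<\pi^2$, put
$$h(u)=\frac{\vartheta}{\sin\vartheta},\qquad\Phi(u)=h^\beta e^{-R^2\vartheta\cot\vartheta/4}\,\mathcal I_\alpha(rh/2).$$
Recall that
$$h=\prod_{n\ge1}\Big(1-\frac u{\pi^2n^2}\Big)^{-1},\qquad-\vartheta\cot\vartheta=-1+2\sum_{n\ge1}\frac u{\pi^2n^2-u}.\tag{4}$$
Since $\mathcal I_\alpha$ has nonnegative Taylor coefficients, $\Phi(u)=\int e^{u\tau}\nu(d\tau)$ for a positive measure $\nu$ on $(0,\infty)$. In this section take $\beta=\alpha$, $R^2=y^2+\eta^2$ and $r=y\eta$.

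Let $\mathbf g_t$, $Y_t$, $B_t$ be independent diffusions generated by $\mathcal L$, by $\partial_y^2+\frac{2\alpha-1}y\partial_y$ with instantaneous reflection at $0$, and by $\Delta_\sigma$. The diffusion generated by $\mathfrak L_s$ is
$$\Big(\mathbf g_t\cdot\big(0,\tfrac12\textstyle\int_0^tY\,dB\big),\,Y_t\Big).$$
Given $Y$, the added central term at time $1$ is Gaussian with covariance $2TI$, where $T=\frac14\int_0^1Y^2$. The Pitman–Yor formula [RY, Ch. XI, §3] reads
$$\mathbb E_y[e^{-\lambda^2T};\,Y_1\in d\eta]=(4\pi)^{-\alpha}\Phi(-\lambda^2)\,\tfrac{2\pi^\alpha}{\Gamma(\alpha)}\eta^{2\alpha-1}d\eta.$$
Hence the transition density is
$$q_1=(4\pi)^{-\alpha}\int p^\tau(z,\sigma)\,\nu(d\tau),\qquad p^\tau:=e^{\tau\Delta_\sigma}p_1.\tag{5}$$
Inserting (1) and rescaling gives the stated formula.

The formula shows that $q_t$ is smooth, symmetric, and even in $y$. By (5) it is strictly positive. Being the smooth transition density of a continuous diffusion, it solves the backward equation $\partial_tq=\mathfrak L_sq$, has mass one, and tends to the Dirac mass as $t\to0$. ∎

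## 3. Sharp estimates for $p^\tau$

Fix $z$. Let $Z_n$, $n\ge1$, be independent Gaussian vectors in $\mathbb C^m$ with mean $z$ and covariance $I_{2m}$. Define $F(Z)\in\mathbb R^k$ by Lévy's area series
$$\lambda\cdot F(Z)=\sum_n\frac{\langle U_\lambda Z_n,Z_n\rangle}{2\pi n}=\sum_n\frac{\langle J_\lambda\operatorname{Re}Z_n,\operatorname{Im}Z_n\rangle}{\pi n}.$$
The terms are independent and centered, with variances $O(n^{-2})$. The $n$th term has characteristic function
$$\det\big(1+U_\lambda^2/\pi^2n^2\big)^{-1/2}\exp\big(-\tfrac12\langle U_\lambda^2(\pi^2n^2+U_\lambda^2)^{-1}z,z\rangle\big).$$
By (1) and (4), the density $f$ of $F(Z)$ therefore satisfies
$$p^\tau(z,\cdot)=(4\pi)^{-m/2}e^{-|z|^2/4}f*\gamma_{2\tau I}.$$
Here $\gamma_\Gamma$ is the centered Gaussian law with covariance $\Gamma$, or its density.

For a real symmetric $m\times m$ matrix $S\ge0$, define the symmetric $k\times k$ matrix $M(S)$ by $\langle M(S)\lambda,\lambda\rangle=\operatorname{tr}(J_\lambda SJ_\lambda^T)$. Since $J$ is injective, $M(I)>0$.

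**Lemma 6.** For all $S\ge0$, we have $f*\gamma_{M(S)}\le e^{\pi^2N^2\operatorname{tr}S/2}f$.

*Proof.* Let $X$ be the $m\times N$ matrix with columns $\operatorname{Re}Z_n/\pi n$, $n\le N$. Its density $\mathsf n(X)=c\exp(-\frac12\sum|\pi nX_n-z|^2)$ satisfies
$$\mathsf n(X+X')+\mathsf n(X-X')\ge2e^{-\pi^2N^2\|X'\|_{HS}^2/2}\,\mathsf n(X).$$
The map $X\mapsto A=XX^T$ sends Lebesgue measure to $c\det A^{(N-m-1)/2}dA$ on the positive cone [Mu, Theorem 2.1.14]. Our choice $N=m+1$ makes the exponent zero. So $A$ has density
$$\mathsf w(A)=c\int_{O(N)}\mathsf n(XO)\,dO,$$
where $X$ is any matrix with $XX^T=A$.

For $v\in\mathbb R^m$, both matrices $[A^{1/2},\pm v]$ have Gram matrix $A+vv^T$. Averaging over the two signs gives $\mathsf w(A+vv^T)\ge e^{-\pi^2N^2|v|^2/2}\mathsf w(A)$. Iterating, $\mathsf w(A)\le e^{\pi^2N^2\operatorname{tr}S/2}\mathsf w(A+S)$. Hence, for every measurable $\chi\ge0$,
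$$\mathbb E\chi(A+S)\le e^{\pi^2N^2\operatorname{tr}S/2}\,\mathbb E\chi(A).$$

Given all the $\operatorname{Re}Z_n$, the law of $F(Z)$ is $\gamma_{M(A+A')}$, where $A'$ comes from the modes $n>N$ and is independent of $A$. Apply the last inequality to $\chi(A)=\gamma_{M(A+A')}(\mathcal B)$, for a Borel set $\mathcal B$, and average over $A'$. This gives the claim for measures, and both densities are continuous. ∎

### Conditioning

Write $Z_n=x_n+\sqrt{\epsilon_n}\,\xi_n$, with all variables independent. The $\xi_n$ are standard Gaussian, $x_n$ has mean $z$ and covariance $(1-\epsilon)I$ for $n\le N$, and $x_n=z$ for $n>N$. Let $f_x$ be the law of $F(Z)$ given $x$. For $\theta\in K$ put
$$\mathcal R_n=(1-\epsilon_nU_\theta/\pi n)^{-1},\qquad\zeta_n=\mathcal R_nx_n.$$
Since $\|\epsilon_nU_\theta/\pi n\|\le\frac{N+1/2}{N+1}$, we have $\mathcal R_n\asymp I$ uniformly. Also
$$\zeta_n-x_n=\frac{\epsilon_nU_\theta\zeta_n}{\pi n},\qquad \Lambda=\sum_n\frac{\langle(\mathcal R_n-1)x_n,x_n\rangle}{2\epsilon_n}.$$
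These identities and differentiation give
$$\nabla_\theta\Lambda=F(\zeta),\qquad\langle\nabla_\theta^2\Lambda\,\lambda,\lambda\rangle=\sum_n\frac{\epsilon_n|\mathcal R_n^{1/2}U_\lambda\zeta_n|^2}{\pi^2n^2}\asymp\sum_n\frac{|U_\lambda\zeta_n|^2}{n^2},\tag{6}$$
$$\Lambda=\theta\cdot F(\zeta)-\sum_n\frac{|\zeta_n-x_n|^2}{2\epsilon_n}.\tag{7}$$

**Lemma 7.** Let $\theta\in K$, $\Gamma\ge0$ and $\sigma=F(\zeta)+\Gamma\theta$. Suppose $c_0I\le\Gamma'-\Gamma\le C_0I$ with $c_0>0$. Then
$$(f_x*\gamma_{\Gamma'})(\sigma)\gtrsim e^{\Lambda-\sigma\cdot\theta+\langle\Gamma\theta,\theta\rangle/2}\det(I+\Gamma+\nabla_\theta^2\Lambda)^{-1/2},$$
with a constant depending only on $\mathbb G,c_0,C_0$.

*Proof.* Expand $F\big((\zeta_n+\sqrt{\epsilon_n}\xi_n)_n\big)=F(\zeta)+F_1+F_2$, where
$$\lambda\cdot F_1=\sum_n\frac{\sqrt{\epsilon_n}\langle U_\lambda\zeta_n,\xi_n\rangle}{\pi n},\qquad\lambda\cdot F_2=\tfrac12\langle Q_\lambda\xi,\xi\rangle,\qquad Q_\lambda=\bigoplus_n\frac{\epsilon_nU_\lambda}{\pi n}.$$
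The vector $v=((\zeta_n-x_n)/\sqrt{\epsilon_n})_n$ lies in $\ell^2$, and $\langle v,\xi\rangle=\theta\cdot F_1$. By the Cameron–Martin formula,
$$(f_x*\gamma_{\Gamma'})(\sigma)=e^{-|v|^2/2}\,\mathbb E\big[e^{-\theta\cdot F_1}\gamma_{\Gamma'}(\Gamma\theta-F_1-F_2)\big].$$
On the event $|F_2|\le C_1$, the argument of $\gamma_{\Gamma'}$ is $\Gamma'\theta-F_1+O(1)$. When the Gaussian exponent is expanded, the terms $\theta\cdot F_1$ cancel. We obtain
$$(f_x*\gamma_{\Gamma'})(\sigma)\gtrsim e^{-|v|^2/2-\langle\Gamma\theta,\theta\rangle/2}(\det\Gamma')^{-1/2}\,\mathbb E\big[e^{-\langle\Gamma'^{-1}F_1,F_1\rangle};\,|F_2|\le C_1\big].$$
By (7), the first exponent is the required one. Without the restriction on $F_2$, the last two factors multiply to $\det(\Gamma'+2\operatorname{Cov}F_1)^{-1/2}$. By (6), $\operatorname{Cov}F_1\asymp\nabla_\theta^2\Lambda$.

It remains to show that the restriction costs at most a factor $2$. Under the probability measure with density proportional to $e^{-\langle\Gamma'^{-1}F_1,F_1\rangle}$, the sequence $\xi$ is centered Gaussian with covariance $I-\Pi$, where $0\le\Pi\le I$ and $\operatorname{rank}\Pi\le k$. The blocks of $Q_\lambda$ are traceless. So every partial sum of $\lambda\cdot F_2$ has mean at most $k\|Q_\lambda\|$ in absolute value, and variance at most $\|Q_\lambda\|_{HS}^2\lesssim|\lambda|^2$. By Fatou's lemma and Chebyshev's inequality, $|F_2|\le C_1$ has probability at least $\frac12$ for some $C_1$ depending only on $\mathbb G$. ∎

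Now take $\theta=\theta(x)$. The gradient $\nabla_\theta\phi_\tau$ lies in the normal cone at $\theta$ of
$$K=\{\theta:\max_{|v|=1}|J_\theta v|^2\le r_0^2\}.$$
That cone is generated by the vectors $M(vv^T)\theta$ with $|J_\theta v|=r_0|v|$. Hence there is $S_x\ge0$ such that
$$\sigma=F(\zeta)+(2\tau I+M(S_x))\theta,\qquad\ell(x):=\theta\cdot\nabla_\theta\phi_\tau=\langle M(S_x)\theta,\theta\rangle=r_0^2\operatorname{tr}S_x.\tag{8}$$

**Proposition 8.** There is $c>0$ such that, for $0\le\tau\le\tau'\le\tau+1$,
$$\int\frac{e^{-D_\tau(x)+c\,\ell(x)}\,dx}{\sqrt{\det(I+H_\tau(x))}}\lesssim p^{\tau'}(z,\sigma)\lesssim\int\frac{e^{-D_\tau(x)}\,dx}{\sqrt{\det(I+H_\tau(x))}}.$$
Since $\ell\ge0$, all three quantities are comparable.

*Proof of the upper bound.* The moment generating function of $f_x*\gamma_{2\tau'I}$ is
$$\mathcal M(\theta)=e^{\tau'|\theta|^2+\Lambda}\prod_n\det\mathcal R_n.$$
The product is bounded on $K$ because $\operatorname{tr}U_\theta=0$. Take $\theta=\theta(x)$ and set $V_n=\mathcal R_n^{1/2}(\epsilon_nU_\lambda/\pi n)\mathcal R_n^{1/2}$. Replacing $\theta$ by $\theta+i\lambda$ replaces $\mathcal R_n$ by $\mathcal R_n^{1/2}(1-iV_n)^{-1}\mathcal R_n^{1/2}$. Thus
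$$\frac{|\mathcal M(\theta+i\lambda)|}{\mathcal M(\theta)}=e^{-\tau'|\lambda|^2}\prod_n\frac{\exp\big(-\frac1{2\epsilon_n}|(1+V_n^2)^{-1/2}V_n\mathcal R_n^{1/2}x_n|^2\big)}{\det(1+V_n^2)^{1/2}}.$$
We have $\|V_n\|\asymp|\lambda|/n$. Using the first $2k$ determinants and (6), the ratio is at most
$$C(1+|\lambda|^2)^{-k}\exp\Big(-\frac{\langle H_\tau\lambda,\lambda\rangle}{C(1+|\lambda|^2)}\Big)\lesssim\big(1+\langle(I+H_\tau)\lambda,\lambda\rangle\big)^{-k}.$$
Fourier inversion gives
$$(f_x*\gamma_{2\tau'I})(\sigma)\lesssim e^{\Lambda+\tau|\theta|^2-\sigma\cdot\theta}\det(I+H_\tau)^{-1/2}.$$
Now integrate against the Gaussian law of $x$.

*Proof of the lower bound.* Fix $r_1\in(\pi N,r_0)$. Convolve the inequality of Lemma 6 with $\gamma_{2\tau'I}$ and integrate it against $e^{-r_1^2\operatorname{tr}S/2}dS$. Since $r_1>\pi N$,
$$(f*\gamma_{2\tau'I})(\sigma)\gtrsim\mathbb E\int_{S\ge0}e^{-r_1^2\operatorname{tr}S/2}\,(f_x*\gamma_{2\tau'I+M(S)})(\sigma)\,dS,$$
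where the expectation is over $x$. For each $x$ keep only the region $I\le S-S_x\le2I$, which has fixed positive volume. By (8), Lemma 7 applies there with $\Gamma=2\tau I+M(S_x)$. So the inner integral is at least a constant times
$$e^{\Lambda+\tau|\theta|^2-\sigma\cdot\theta}\,e^{(r_0^2-r_1^2)\operatorname{tr}S_x/2}\det(I+H_\tau+M(S_x))^{-1/2}.$$
Finally, $\det(I+H_\tau+M(S_x))\lesssim(1+\operatorname{tr}S_x)^k\det(I+H_\tau)$. The polynomial factor is absorbed because $r_0>r_1$. ∎

## 4. The measure $\nu$

Return to general $\beta,R,r$ as in §2. Constants may now depend on $\beta$. Put
$$\psi(u)=\frac{2rh-R^2\vartheta\cot\vartheta}4=\frac{2r-R^2}4+\frac12\sum_{n\ge1}\big(R^2-2(-1)^nr\big)\frac u{\pi^2n^2-u},$$
$$\tau_0=\psi'(0)=\frac{R^2+r}{12},\qquad E(\tau)=\sup_{0\le u<\pi^2}(u\tau-\psi(u)).$$
For the parameters used in §2, these agree with the definitions in §1.

For $0\le u<\pi^2$ and $\delta=\pi^2-u$, the series shows that $\psi'\asymp R^2\delta^{-2}$, that $\psi''\asymp R^2\delta^{-3}$, and that $\psi''$ is nondecreasing. The function $E$ is convex, nonnegative and $\pi^2$-Lipschitz. If $R=0$, then $E=\pi^2\tau$. If $R>0$, Legendre duality gives
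$$E'(\tau_0)=0,\qquad E''(\tau)\asymp R\tau^{-3/2}\lesssim1/\tau\quad(\tau\ge\tau_0).\tag{9}$$
Define
$$\delta_\tau=(1+\tau)^{-1}+R(1+\tau)^{-1/2},\qquad w(\tau)=(1+\tau)^{-1/2}\delta_\tau^{\alpha-\beta}(r+\delta_\tau)^{1/2-\alpha}.$$

**Lemma 9.** If $P>0$ and $\tau^{k/2}P(\tau)$ is nondecreasing, then, uniformly in $P,R,r$,
$$\int P\,d\nu\asymp\int_{\tau_0}^\infty P(1+\tau)\,w(\tau)\,e^{-E(\tau)}\,d\tau.$$

*Proof.* We use the standard estimates, for $v\ge0$,
$$\mathcal I_\alpha(v)\asymp(1+v)^{1/2-\alpha}e^v,\qquad \mathsf b(v):=v\mathcal I_\alpha'(v)/\mathcal I_\alpha(v)=v+O(1).$$
Bessel's equation then gives $v\mathsf b'=v^2-\mathsf b^2-(2\alpha-2)\mathsf b=O(1+v)$.

Fix $u\in[0,\pi^2)$. Put $\delta=\pi^2-u$, $\kappa=\pi^2R^2/(2\delta)$ and $\varsigma=\sqrt{1+\kappa}/\delta$. Note that $h\asymp1/\delta$ and $rh\lesssim\kappa$. Let $T$ have law $e^{u\tau}\nu(d\tau)/\Phi(u)$. Differentiating $\log\Phi$ twice gives
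$$\mathbb ET=\psi'(u)+O(1/\delta),\qquad\operatorname{Var}T\lesssim\varsigma^2.$$
Set $\tau(u)=\psi'(u)+A\varsigma$, where $A$ is a large constant. Then $\tau(u)\asymp(1+\kappa)/\delta$. We first show that the density of $T$ at $\tau(u)$ is comparable to $1/\varsigma$.

*Step 1: lower bound.* Split off the factor $n=1$ of $h^\beta e^{-R^2\vartheta\cot\vartheta/4}$, using (4). This writes $T=T_1+T_2$ with independent summands, where $\delta T_1$ has the noncentral gamma density
$$\frac{v^{\beta-1}e^{-v-\kappa}}{\Gamma(\beta)}\mathcal I_\beta(2\sqrt{\kappa v})\asymp v^{\beta-1}(1+\sqrt{\kappa v})^{1/2-\beta}e^{-(\sqrt v-\sqrt\kappa)^2}$$
and mean $\beta+\kappa$. With probability at least $\frac12$ we have $T_2=\mathbb ET_2+O(\varsigma)$. In that case
$$\delta(\tau(u)-T_2)=\kappa+(A+O(1))\sqrt{1+\kappa}.$$
For $A$ large and fixed, the gamma density at such points is $\gtrsim(1+\kappa)^{-1/2}$. This proves the lower bound.

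*Step 2: upper bound.* Replace $u$ by $u+iv$, with $v$ real. The modulus of the factor $n=1$ is multiplied by
$$(1+v^2/\delta^2)^{-\beta/2}e^{-\kappa v^2/(\delta^2+v^2)}.$$
The modulus of the product of the factors $n\ge2$ is multiplied by $O((1+|v|)^{-1})$. Since $|h(u+iv)|\le h(u)$, the moduli of $\mathcal I_\alpha(rh/2)$ and $rh\,\mathcal I_\alpha'(rh/2)$ do not increase. Also, at $u+iv$,
$$|h'/h|\lesssim1+|\delta-iv|^{-1},\qquad|(\vartheta\cot\vartheta)'|\lesssim1+|\delta-iv|^{-2}.$$
Combining these facts,
$$\frac{|\Phi'(u+iv)|}{\Phi(u)}\lesssim\frac{1+\kappa}\delta\Big(1+\frac{v^2}{\delta^2}\Big)^{-(\beta+1)/2}e^{-\kappa v^2/(\delta^2+v^2)}.$$
The integral in $v$ is $O(\sqrt{1+\kappa})$. By Fourier inversion, $T$ has a continuous density on $(0,\infty)$, bounded at $\tau$ by $C\sqrt{1+\kappa}/\tau$. At $\tau(u)$ this is $O(1/\varsigma)$.

*Step 3: removing the tilt.* For $\tau=\tau(u)$ we have $\delta\asymp\delta_\tau$ and $\varsigma^2\asymp\tau/\delta$. Moreover $\Phi(u)\asymp\delta^{-\beta}(1+r/\delta)^{1/2-\alpha}e^{\psi(u)}$. Since $\psi''(u)\asymp\kappa/\delta^2$,
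$$0\le E(\tau)-(u\tau-\psi(u))\le\sup_{0\le v<\delta}\big(A\varsigma v-\tfrac12\psi''(u)v^2\big)\lesssim1.\tag{10}$$
As $u$ varies, $\tau(u)$ covers $[\tau_1,\infty)$, where $\tau_1=\tau_0+L$ and $1\le L\asymp1+R$. Therefore $d\nu\asymp we^{-E}d\tau$ on $[\tau_1,\infty)$. A unit shift changes $we^{-E}$ by a bounded factor, so
$$\int_{\tau_1}^\infty P\,d\nu\asymp\int_{\tau_1-1}^\infty P(1+\tau)\,we^{-E}\,d\tau.\tag{11}$$

*Step 4: the remaining range.* On $[\tau_0,\tau_0+2L]$ we have $1+\tau\asymp L^2$ and $\delta_\tau\asymp1$. The argument for (10), with $u=0$, gives $we^{-E}\asymp\Phi(0)/L$ there. By the monotonicity assumption on $P$, both sides of (11) are $\gtrsim\Phi(0)P(\tau_1)$, and the part omitted on the right is $\lesssim\Phi(0)P(\tau_1)$.

The part omitted on the left is at most $P(\tau_1)\tau_1^{k/2}\int\tau^{-k/2}d\nu$. Here
$$\int\tau^{-k/2}d\nu=c\int_0^\infty\Phi(-\lambda^2)\lambda^{k-1}d\lambda\le c\,\Phi(0)\int_0^\infty j(\lambda)^\beta e^{-R^2(\lambda\coth\lambda-1)/4}\lambda^{k-1}d\lambda\lesssim\frac{\Phi(0)}{L^{k}}.$$
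So that part is also $\lesssim\Phi(0)P(\tau_1)$. ∎

## 5. Proofs of Theorems 2 and 3

### Theorem 2

The estimate for $p_1$ is Proposition 8 with $\tau=\tau'=0$.

The function $\tau^{k/2}p^\tau=c\int p_1(z,\sigma-\sigma')e^{-|\sigma'|^2/4\tau}d\sigma'$ is increasing in $\tau$. So Lemma 9 applies to (5). Now use Proposition 8 with $\tau'=\tau+1$, and note that $r+\delta_\tau\asymp W(\tau)$. This gives the estimate for $q_1$.

It remains to identify the minima. Put $\Psi(x,\tau)=D_\tau(x)+E(\tau)$ and $\Psi_*=\min\Psi$. Testing with $\theta=0$ and $u=1$, and using (6), we get
$$|x|^2+|z|^2\lesssim D_\tau,\qquad\tau\lesssim E+y^2+\eta^2,\qquad\|H_\tau\|\lesssim\tau+D_\tau.\tag{12}$$
In particular the continuous function $\Psi$ is coercive. Rescaling gives
$$q_t\asymp t^{-\frac{m+k}2-mN-1}\iint\omega_t\,e^{-\Psi/t}\,dx\,d\tau,\qquad\omega_t=\frac{\big[(y+\frac t{\sqrt{t+\tau}})(\eta+\frac t{\sqrt{t+\tau}})\big]^{s-1/2}}{\sqrt{(t+\tau)\det(tI+H_\tau)}}.\tag{13}$$
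By (12) and (13), $-t\log q_t\to\Psi_*$ as $t\to0$. The number $\Psi_*$ does not depend on $s$, so we may compute it at $s=\frac12$.

In that case $2q_t$ is the sum of two heat kernels of $\mathcal L+\partial_y^2+\frac{y^2}4\Delta_\sigma$ on $\mathbb G\times\mathbb R$, with poles $(g',\pm\eta)$. Léandre's theorem ([Le]; see [BN] for noncompact manifolds) says that $-4t\log$ of such a kernel tends to the squared control distance. Replacing $y(\cdot)$ by $|y(\cdot)|$ along a path shows that $(g',\eta)$ is at least as close to $(g,y)$ as $(g',-\eta)$ is. Hence $\Psi_*=d^2/4$. The same argument on $\mathbb G$ gives $\min D_0=d_{\mathbb G}^2/4$. ∎

### Theorem 3

Here $U_\lambda^2=|\lambda|^2I$. Take $\beta=\alpha+m/2$, $R^2=|z|^2+y^2+\eta^2$ and $r=y\eta$, with $E,\tau_0,w$ as in §4. Theorem 1 becomes $q_1=c\int\tau^{-k/2}e^{-|\sigma|^2/4\tau}d\nu$. By Lemma 9,
$$q_1\asymp\int_{\tau_0}^\infty(1+\tau)^{-k/2}w(\tau)e^{-\chi(\tau)}d\tau,\qquad\chi(\tau)=E(\tau)+\frac{|\sigma|^2}{4(1+\tau)}.$$
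Both sides of the claimed estimate are continuous and positive. So we may assume that $R>0$ and that $\rho$ is large.

By (9), the minimizer $\tau_*\ge\tau_0$ of the convex function $\chi$ satisfies $\chi'(\tau_*)=0$. That is,
$$\tau_*=\psi'(u),\qquad u=\frac{|\sigma|^2}{4(1+\tau_*)^2}<\pi^2.$$
Thus $1+\tau_*\gtrsim\rho^2$. If $u\le1$, then $\tau_*\lesssim R^2$. If $u>1$, then $\tau_*\le|\sigma|$. Hence $\tau_*\asymp\rho^2$.

For $\tau\ge\tau_0$ in $[\tau_*/2,2\tau_*]$, (9) gives $\chi''\asymp R\rho^{-3}+|\sigma|^2\rho^{-6}\asymp\rho^{-2}$. So $\chi\le\chi(\tau_*)+C$ on $[\tau_*,\tau_*+\rho]$. By convexity, for all $\tau\ge\tau_0$,
$$\chi(\tau)\ge\chi(\tau_*)+c|\tau-\tau_*|/\rho-C.$$
The weight $(1+\tau)^{-k/2}w(\tau)$ differs from its value at $\tau_*$ by a factor at most $C(1+|\tau-\tau_*|/\rho)^C$. Therefore, with $\delta$ as in Theorem 3,
$$q_1\asymp\rho^{1-k}w(\tau_*)e^{-\chi(\tau_*)}\asymp\rho^{-k}\delta^{-m/2}(y\eta+\delta)^{s-1/2}e^{-\chi(\tau_*)}.$$
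Since $E$ is Lipschitz, $\chi(\tau_*)=\min_{\tau\ge\tau_0}(E(\tau)+|\sigma|^2/4\tau)+O(1)$. This last minimum is homogeneous of degree two under dilations. It therefore equals $\lim_{t\to0}(-t\log q_t)=d^2/4$. ∎

## 6. Proof of Theorem 4

From now on $E$ and $\tau_0$ are again as in §1.

### Lower bounds

The function
$$\langle\mathcal R_nx_n,x_n\rangle=\sup_v\{2\langle v,x_n\rangle-\langle\mathcal R_n^{-1}v,v\rangle\}$$
is jointly convex in $(x,\theta)$. So $\phi_0-C|x|^2$ is jointly concave for a suitable $C$. Let $\theta=\theta(x)$ maximize $\phi_\tau(x,\cdot)$, so that $\nabla_\theta\phi_\tau\cdot(\theta'-\theta)\le0$ for $\theta'\in K$. Then
$$\phi_\tau(x',\theta')\le D_\tau(x)+\langle\nabla_x\phi_\tau,x'-x\rangle+C|x'-x|^2-\tau|\theta'-\theta|^2.$$
Subtract $(\tau'-\tau)|\theta'|^2$ and maximize over $\theta'$. For $\tau'>0$ this gives
$$D_{\tau'}(x')\le D_\tau(x)+\langle\nabla_x\phi_\tau,x'-x\rangle+C|x'-x|^2-(\tau'-\tau)|\theta|^2+\frac{(\tau'-\tau)^2|\theta|^2}{\tau'}.\tag{14}$$
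For $\tau'=\tau=0$ the same holds without the last two terms. Optimizing over $x'$ with $\tau'=\tau$ yields
$$|\nabla_x\phi_\tau(x,\theta(x))|^2\lesssim D_\tau(x)-\min D_\tau.\tag{15}$$

By (14) and (15), $D_0\le d_{\mathbb G}^2/4+C$ on the unit ball about a minimizer. By (12), $\|H_0\|\lesssim1+d_{\mathbb G}^2$ there. Theorem 2 now gives the lower bound in (3).

For $q_1$, let $(x_*,\tau_*)$ minimize $\Psi$. We claim that $\Psi\le\Psi_*+C$ on the box
$$|x-x_*|\le1,\qquad0\le\tau-\tau_*\le\sqrt{1+\tau_*}.$$
If $\tau_*\le1$, use (14), (15) at $\tau_*$ and the fact that $\Psi$ is Lipschitz in $\tau$. If $\tau_*>1$, use (9), (14) and (15), which bound all terms except the linear one, $(E'(\tau_*)-|\theta|^2)(\tau-\tau_*)$. Its coefficient vanishes if $\tau_*>\tau_0$, by minimality. It is nonpositive if $\tau_*=\tau_0$, by (9). This proves the claim.

Since $d\le d_{\mathbb G}+|y-\eta|\lesssim\rho$, (12) gives $1+\tau+\|H_\tau\|\lesssim\rho^2$ on the box. Using also $\tau\ge\tau_0$,
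$$(y+\rho^{-1})(\eta+\rho^{-1})\lesssim W\lesssim1+y\eta.$$
Integrating over the box proves the bound for $q_1$.

### Upper bound

In this subsection $\tau=0$ and $d$ stands for $d_{\mathbb G}$. Since $p_1$ is bounded, assume $d\ge1$.

On the Heisenberg group with $m$ generators, [El, Li1] give
$$p_1\asymp d^{m-2}(1+|z|d)^{-(m-1)/2}e^{-d^2/4}.$$
This settles $m=2$, and shows that the exponent $m-2$ is attained at $z=0$. Assume now $m\ge3$.

By Proposition 8, if $C_2$ is large, the region $\ell>C_2$ carries at most half of the integral for $p_1$. The factor $\det(I+H_0)^{-1/2}$ is a constant times the volume of the ellipsoid
$$\Theta(x)=\{\theta':\langle(I+H_0)(\theta'-\theta(x)),\theta'-\theta(x)\rangle\le1\},$$
and these ellipsoids lie in a fixed ball. Hence
$$p_1\lesssim e^{-d^2/4}\sum_{L=1}^\infty e^{-L}|\Omega_L|,\qquad\Omega_L=\{(x,\theta'):D_0(x)\le\tfrac{d^2}4+L,\ \ell(x)\le C_2,\ \theta'\in\Theta(x)\}.$$
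It suffices to prove $|\Omega_L|=O(d^{m-2})$, where for the rest of this proof the constants in $O(\cdot)$ may grow polynomially in $L$.

Fix $(x,\theta')\in\Omega_L$, and compute $\zeta$ at $\theta=\theta(x)$. Put
$$e_n=\zeta_n-z-U_\theta\zeta_n/\pi n.$$
Then $e_n=0$ for $n>N$. For $n\le N$ we have $e_n=(1-\epsilon)\nabla_{x_n}\phi_0$, which is $O(1)$ by (15). By (8), $F(\zeta)=\sigma+O(1)$. By (7),
$$D_0=\frac{|z|^2}4+\frac12\sum_n|\zeta_n-z|^2+\frac\epsilon{2(1-\epsilon)}\sum_n|e_n|^2+\ell.$$

Let $\mathbf u\in L^2([0,1];\mathbb R^m)$ have Fourier coefficients $\hat{\mathbf u}(0)=z$ and $\hat{\mathbf u}(n)=z-\zeta_n$ for $n\ge1$. The last identity gives $\|\mathbf u\|^2=d^2+O(1)$.

The primitive $\mathbf c(r)=\int_0^r\mathbf u$ has $\hat{\mathbf c}(n)=i\zeta_n/2\pi n$ for $n\ge1$. So the $n$th coefficient of $\mathbf u+2J_{\theta'}\mathbf c$ is $-e_n+U_{\theta'-\theta}\zeta_n/\pi n$. By (6) and the definition of $\Theta(x)$, this sequence has $\ell^2$ norm $O(1)$. Thus, for a constant vector $v\in\mathbb R^m$,
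$$\mathbf u+2J_{\theta'}\mathbf c=v+O_{L^2}(1).\tag{16}$$
Solving this linear differential equation gives $\mathbf u(r)=e^{-2rJ_{\theta'}}v+O_{L^2}(1)$. Since $x_n=z-(1-\epsilon)\hat{\mathbf u}(n)+\epsilon e_n$ for $n\le N$, we obtain
$$|v|=d+O(1),\qquad x=(z,\dots,z)+T_{\theta'}v+O(1),\tag{17}$$
where $T_{\theta'}$ is linear and $\|T_{\theta'}\|\le1$.

Evaluating the Fourier series of $\mathbf c$ at $0$ gives $\hat{\mathbf c}(0)=z/2-2\sum_{n\ge1}\operatorname{Re}\hat{\mathbf c}(n)$. By Parseval's identity,
$$\int_0^1\langle J_{\theta'}\mathbf c,\mathbf u\rangle=2\sum_{n\ge1}\langle J_{\theta'}\hat{\mathbf c}(n),\hat{\mathbf u}(n)-z\rangle=-2\theta'\cdot F(\zeta).$$
Pairing (16) with $\mathbf u$ therefore gives
$$v\cdot z+4\theta'\cdot\sigma=d^2+O(d).\tag{18}$$

Let $\mathcal V$ be the set of $(v,\theta')$, with $\theta'$ in the fixed ball, satisfying $|v|=d+O(1)$ and (18). As $|z|\le d$, these conditions persist, with larger constants, when $v$ moves by at most $1$. For each $\theta'$, choose a maximal $1$-separated set of admissible $v$. By (17), balls of radius $O(1)$ about their images cover the corresponding section of $\Omega_L$. Hence $|\Omega_L|=O(|\mathcal V|)$, after enlarging the constants defining $\mathcal V$.

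Since $d^2\asymp|z|^2+|\sigma|$, at least one of the following cases holds.

* $|\sigma|\gtrsim d^2$. The vector $v$ ranges over a set of volume $O(d^{m-1})$. For each $v$, (18) confines $\theta'$ to a slab of width $O(1/d)$.
* $|z|\gtrsim d$. For each $\theta'$, (18) confines the component of $v$ along $z$ to an interval of length $O(1)$. Given that component, the orthogonal part $v^\perp\in\mathbb R^{m-1}$ is $O(d)$, and $|v^\perp|^2$ lies in an interval of length $O(d)$. As $m\ge3$, such $v^\perp$ fill a volume $O(d^{m-3}\cdot d)$.

In both cases $|\mathcal V|=O(d^{m-2})$. This proves (3).

Finally, on an open dense set of points $g$ one has $p_t(g)\sim c(g)t^{-(m+k)/2}e^{-d_{\mathbb G}^2/4t}$ as $t\to0$, by Ben Arous's expansion [BA] and Agrachev's theorem on smooth points [Ag]. By scaling, the exponent $-k$ cannot be improved on any step-two group. ∎

## 7. Proof of Theorem 5

We treat $q_t$. The proof for $p_t$ is the same without the variable $\tau$. Fix the two points and use (13). If $y\eta>0$, the numerator of $\omega_t$ is comparable to $1$ for $t\le1$, and we replace it by $1$. Otherwise $s$ is rational.

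The function $\phi_\tau$ is a polynomial in $(x,\tau)$ whose coefficients are analytic near the compact semialgebraic set $K$. The function $\psi$ is meromorphic near $[0,\pi^2]$. Hence $\theta(x)$, $\Psi$ and $\omega_t$ are globally subanalytic, that is, definable in $\mathbb R_{\rm an}$.

The theorem of Comte, Lion and Rolin [CLR] states that the finite volumes in a globally subanalytic family are given by a polynomial in globally subanalytic functions and their logarithms. Apply it to
$$V(t)=\iint_{\Psi\le\Psi_*+t}\omega_t\,dx\,d\tau\in(0,\infty).$$
Puiseux expansion gives $V(t)\sim c\,t^{a'}|\log t|^b$ as $t\to0$, with $c>0$, $a'\in\mathbb Q$ and an integer $b\ge0$. By (12), $V$ is locally bounded on $(0,\infty)$ and grows at most polynomially at infinity. Consequently $V(nt)\le Cn^CV(t)$ for $n\ge1$ and $t\le\frac12$. Also $\omega_t\le n^C\omega_{nt}$. Therefore
$$e^{-1}V(t)\le\iint\omega_t\,e^{-(\Psi-\Psi_*)/t}\,dx\,d\tau\le\sum_{n\ge1}e^{1-n}n^CV(nt)\le CV(t).$$
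With (13), this proves the estimate.

**A logarithm occurs.** Take $m=6$, $k=3$ and
$$J_\lambda=\begin{pmatrix}0&-B_\lambda\\B_\lambda&0\end{pmatrix},\qquad B_\lambda=\begin{pmatrix}\lambda_1&0&0\\0&\lambda_1+\lambda_2&\lambda_3\\0&\lambda_3&\lambda_1-\lambda_2\end{pmatrix}.$$
By (1), $p_1(0,(L,0,0))=c\,(f_1*f_2)(L)$. Here $f_1(u)=\operatorname{sech}^2(\pi u/2)\asymp e^{-\pi|u|}$, and $f_2$ has Fourier transform
$$\lambda_1\mapsto\int_0^\infty j(\lambda_1+r)\,j(\lambda_1-r)\,r\,dr.$$
The function $f_2$ is positive, being a multiple of a restriction of the heat kernel of the group defined by the lower $2\times2$ block. Its Fourier transform is analytic for $|\operatorname{Im}\lambda_1|<\pi$. Hence
$$\int e^{\vartheta u}f_2(u)\,du=\int_0^\infty\frac{(r^2+\vartheta^2)\,r\,dr}{\sinh^2r+\sin^2\vartheta}\sim\pi^2\log\frac1{\pi-\vartheta}\qquad(\vartheta\uparrow\pi).$$
Karamata's Tauberian theorem gives $\int_{-\infty}^Le^{\pi u}f_2\,du\sim\pi^2\log L$. It follows that, for $L\ge2$,
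$$e^{\pi L}(f_1*f_2)(L)\asymp\int\min(1,e^{-2\pi(u-L)})\,e^{\pi u}f_2(u)\,du\asymp\log L.$$
Thus $p_t(0,(1,0,0))\asymp t^{-6}|\log t|\,e^{-\pi/t}$. ∎
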